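# Asymptotic growth of the number of topological types of real algebraic surfaces

Claude

*Autonomous unpublished manuscript*

## Introduction

For surfaces in 3-space, Hilbert's 16th problem asks for the number of sheets, their form and their position. The first two together make up the homeomorphism type of the real point set. Let $H_d$ be the number of homeomorphism types of $Y_{\mathbf R}$, where $Y$ runs over the nonsingular real surfaces of degree $d$ in $P^3$. The classification is complete only up to degree 4 (see [6]):

| $d$ | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $H_d$ | 1 | 3 | 5 | 66 |

Orevkov and Kharlamov [14] proposed to study such numbers asymptotically. They showed that the logarithm of the number of isotopy types of plane curves has order $d^2$, and that the order drops to $d^{3/2}$ for maximal $T$-curves. They also raised the questions of the leading coefficient and of which restrictions affect it. The Arnold inequalities improve its upper bound [11], but the constructions remain far below that bound.

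Here both questions are answered for the homeomorphism types of surfaces. We prove that
$$\log H_d\sim\frac{\pi\sqrt2}{3}\,d^{3/2}.$$
The coefficient is dictated by a single restriction, the Arnold–Kharlamov inequality. We also find the distribution of the genera of the sheets in a typical homeomorphism type. The formula is universal: multiplied by $\sqrt{L^3}$, it holds for the surfaces in $|dL|$, where $L$ is any real ample divisor on any nonsingular real threefold whose real part is non-empty and orientable.

An exact coefficient is somewhat unexpected, since the simplest extremal problems for surfaces are unsolved even asymptotically. The maximal number of sheets and the maximal total genus are both only known to lie between about $\frac38d^3$ and $\frac5{12}d^3$ (Bihan [3], Brugallé [4]). The count turns out not to depend on these unknown constants. Our method does not determine them, nor does it give a coefficient for isotopy classes (see 2.2).

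The lower bound requires surfaces with very many sheets whose genera are prescribed exactly and together exhaust the Arnold–Kharlamov bound. Ancona [1] produces of the order of $d^3$ copies of a fixed sheet in any threefold, with a non-sharp constant. Viro's $M$-surfaces [15] reach the bound, but with one large sheet. Our construction borrows several ideas: the layers of Harnack curves from [15], linking numbers as a measure of homology from [8], the packing of a Newton polytope by small ones from [3], and sums of Chebyshev polynomials from [5]. Counting by partitions is modelled on [14; 1.3].

**Notation.** The number of partitions of $n$ is denoted by $p(n)$. By the Hardy–Ramanujan formula [7],
$$\log p(n)=\pi\sqrt{2n/3}+O(\log n).\tag{1}$$
A partition $\lambda$ is regarded as a multiset with sum $|\lambda|$, and $\lambda\subset\mu$ means inclusion of multisets. For a closed surface $M$, the partition $\lambda(M)$ has one part $g-1$ for each orientable component of genus $g\ge2$.

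A *sheet* of a real polynomial $f(x,y,z)$ is a compact connected component of $\{f=0\}\subset\mathbf R^3$ on which $df$ does not vanish. Up to a small isotopy, a sheet survives any perturbation of $f$ which is $C^1$-small near it. The *size* of $f$ is the largest of its degrees in $x$, in $y$ and in $z$.

## 1. Surfaces in projective space

### 1.1. Surfaces up to homeomorphism

Our main result is the following.

**Theorem 1.** $\ \log H_d=\dfrac{\pi\sqrt2}{3}\,d^{3/2}+O(d^{35/24})$.

It follows from one restriction and one construction. The restriction is due to Arnold [2] for double planes and to Kharlamov in general (see [6]). We recall the proof.

**Lemma 2.** *Let $Y$ be a connected nonsingular real projective surface. Let $r$ be the number of components of $Y_{\mathbf R}$ homeomorphic to $P^2_{\mathbf R}$, and let $E$ be the sum of $|\chi(S)|$ over the components $S$ with $\chi(S)<0$. Then $E\le h^{1,1}(Y)+r-2$.*

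*Proof.* Let $h_\pm$ be the dimensions of the $(\pm1)$-eigenspaces of the conjugation in $H^{1,1}(Y)$. The conjugation interchanges $H^{p,q}$ and $H^{q,p}$, so the Lefschetz formula gives $\chi(Y_{\mathbf R})=2+h_+-h_-$.

Invariant classes are orthogonal to the anti-invariant class of a hyperplane section. By the Hodge index theorem, the intersection form on the invariant part of $H^2(Y;\mathbf R)$ therefore has exactly $h_+$ negative squares. The $s$ spherical components of $Y_{\mathbf R}$ give orthogonal invariant classes of square $-2$, whence $s\le h_+$. Thus
$$E=2s+r-\chi(Y_{\mathbf R})\le h_++h_-+r-2.\qquad\square$$

The construction is carried out in 1.2 and 1.3.

**Proposition 3.** *For every 3-dimensional convex polytope $K\subset\mathbf R^3_{\ge0}$ there is a constant $C$ such that the following holds for all large $d$. Let $\lambda=(\lambda_1,\dots,\lambda_l)$ be a partition with*
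$$l\le d^2,\qquad \lambda_i\le d^2,\qquad |\lambda|\le 2\operatorname{vol}(K)\,d^3-Cd^{35/12}.$$
*Then some real polynomial with exponents in $dK$ has $l$ distinct sheets of genera $\lambda_1+1,\dots,\lambda_l+1$.*

*Proof of Theorem 1. Upper bound.* A surface $Y$ of degree $d\ge2$ has $h^{1,1}=\frac13(2d^3-6d^2+7d)$, and $Y_{\mathbf R}$ has at most one non-orientable component. By Lemma 2,
$$|\lambda(Y_{\mathbf R})|\le d^3/3.\tag{2}$$
The type of $Y_{\mathbf R}$ is determined by $\lambda(Y_{\mathbf R})$, the numbers of spheres and of tori, and the type of the non-orientable component, if there is one. By the Smith–Thom inequality, each of the last three data takes $O(d^3)$ values. Hence $H_d\le d^{O(1)}p([d^3/3])$, and (1) applies.

*Lower bound.* Let $K$ be the standard simplex, of volume $\frac16$, and put $N=[d^3/3-Cd^{35/12}]$. At most $Np(N-d^2)$ partitions of $N$ have a part exceeding $d^2$. By transposition, the same bound holds for partitions with more than $d^2$ parts. By (1) this bound is $o(p(N))$. So, for large $d$, at least $\frac12p(N)$ partitions $\lambda$ of $N$ satisfy the hypotheses of Proposition 3.

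For each of them, a small perturbation of the resulting polynomial defines a nonsingular surface $Y$ of degree $d$ with $\lambda\subset\lambda(Y_{\mathbf R})$. The type of $Y_{\mathbf R}$ need not determine $\lambda$, since $Y$ may have other components. Within a given type, however, $\lambda$ is determined by the complementary partition $\lambda(Y_{\mathbf R})\setminus\lambda$. By (2) the latter is a partition of a fixed number not exceeding $Cd^{35/12}+1$. Hence
$$H_d\ \ge\ \frac{p(N)}{2\,p([Cd^{35/12}]+1)},$$
and (1) completes the proof. $\square$

### 1.2. One sheet of large genus

We detect the genus of a sheet by two linked graphs lying on its opposite sides. The *linking rank* of disjoint compact graphs $\Gamma_+,\Gamma_-\subset\mathbf R^3$ is the rank of the linking pairing $H_1(\Gamma_+;\mathbf Q)\times H_1(\Gamma_-;\mathbf Q)\to\mathbf Q$. All our graphs are piecewise linear.

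**Lemma 4.** *For every large even $m$ there are a polynomial $F$ of size $m$ and compact graphs $\Gamma_\pm\subset\{\pm F>0\}$ of linking rank at least $2m^3-O(m^2)$. Each of the two graphs can be made connected by adding $O(1)$ straight lines.*

*Proof. The polynomial.* For $r=0,1,2,3$ put
$$u_r(x)=\prod_{\nu=1}^m\left(x-rm-\nu+\tfrac12\right).$$
At an integer $i$, the sign of $u_r$ is $(-1)^i$ if $rm\le i\le(r+1)m$, and is $+$ otherwise. Let $\bar\nu\in\{0,1\}$ be the parity of $\nu$. For $0<\varepsilon\ll\delta\ll1$ set
$$P=\sum_{\nu=0}^m\delta^{\nu^2}y^\nu u_{\bar\nu}(x),\qquad Q=\sum_{\nu=0}^m\delta^{\nu^2+2m\nu}y^\nu u_{2+\bar\nu}(x),$$
$$F=\sum_{k=0}^m\varepsilon^{k^2}z^kF_k(x,y),$$
where $F_k=P$ for even $k$ and $F_k=Q$ for odd $k$.

For each pair of signs $\eta,\zeta$ consider the rectangular grid with nodes
$$(i,\ \eta\delta^{-2j},\ \zeta\varepsilon^{-2k}),\qquad 0\le i\le4m,\quad 0\le j\le 2m,\quad 0\le k\le m.$$
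We use $(i,j,k)$ as coordinates on it. The nodes with a given $k$ form a *layer*.

For $|y|=\delta^{-2j}$, the dominant term of $P$ has $\nu=\min(j,m)$, and that of $Q$ has $\nu=\max(j-m,0)$. Between two consecutive such values of $|y|$, all terms are negligible except those which are dominant at the two ends. The same holds for the terms of $F$ with respect to $|z|$, the $k$-th term being dominant on the $k$-th layer. Moreover, each $u_r$ has at most one root in $[i,i+1]$, and that root is simple. Choosing first $\delta$ and then $\varepsilon$, we obtain:

(∗) *If $F$ has the same sign at the two ends of an edge of the grid, then it has this sign along the whole edge.*

*The graphs.* A *block* is the part of one of the four grids given by $rm<i<(r+1)m$ and by either $0<j<m$ (a lower block) or $m<j<2m$ (an upper block). The table lists the signs of $F$ at the nodes of some blocks. An entry $a\,;\,b$ means $a$ for even $j$ and $b$ for odd $j$.

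| block | $k$ even | $k$ odd | keep if | kind |
|---|---|---|---|---|
| lower, $r=0$ | $(-1)^i\,;\ \eta$ | $\zeta$ | $\zeta=-\eta$ | I |
| lower, $r=1$ | $+\,;\ \eta(-1)^i$ | $\zeta$ | $\zeta=-1$ | I |
| upper, $r=2$ | $+$ | $\zeta(-1)^i\,;\ \zeta\eta$ | $\zeta=-\eta$ | I |
| upper, $r=3$ | $+$ | $\zeta\,;\ \zeta\eta(-1)^i$ | $\zeta=-1$ | I |
| lower, $r=2$ | $\eta^j$ | $\zeta(-1)^i$ | $\eta=-1$ | II |
| upper, $r=0$ | $(-1)^i$ | $\zeta\eta^j$ | $\eta=-1$ | II |

We keep two blocks from each row, that is, eight of kind I and four of kind II. Let $\Gamma_\pm$ be the union, over these twelve blocks, of the subgraphs spanned by the nodes of sign $\pm$. By (∗), $\Gamma_\pm\subset\{\pm F>0\}$. Different blocks have disjoint convex hulls, so their linking ranks add up.

*Blocks of kind I.* Every second layer has a constant sign $s$. In the remaining, *mixed*, layers the sign is $-s$, except at the nodes of one class of $(i,j)$ modulo 2. Call these nodes *holes*. The subgraph of sign $s$ is connected. The subgraph of sign $-s$ has one component in each mixed layer, and one vertical line meets all these components.

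For a hole $a$ not too close to the boundary of the block, put $a'=a+(2,0,0)$. Let $\beta_a$ be the boundary of the horizontal $2\times2$ square centred at $a$. Let $\alpha_a$ be the boundary of the vertical $2\times2$ square whose vertical sides have midpoints $a$ and $a'$. Then $\alpha_a$ has sign $s$ and $\beta_a$ has sign $-s$.

The cycle $\alpha_a$ meets the mixed layers only at $a$ and $a'$. So $\operatorname{lk}(\alpha_a,\beta_b)$ is $\pm1$ for $b\in\{a,a'\}$ and is $0$ otherwise. This matrix is triangular and nondegenerate, of size $m^3/8-O(m^2)$.

*Blocks of kind II.* After shifting $i$ or $j$ by one if necessary, the layers have alternately the signs $(-1)^i$ and $(-1)^j$. In each layer the subgraph of either sign consists of parallel rods. Each rod is joined by vertical edges to all rods of the same sign in the adjacent layers. So both subgraphs are connected.

For $i\equiv j\pmod 2$ define a cycle $\gamma_{i,j,k}$ of sign $(-1)^i$ as follows. Take the four vertical edges between the layers $k$ and $k+1$ over the corners of $[i,i+2]\times[j,j+2]$. Join them by two segments parallel to the $y$-axis in the layer of sign $(-1)^i$, and by two segments parallel to the $x$-axis in the other layer.

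Let $i$ be even and $i'$ odd. If $k\ne k'$, or $|i-i'|>1$, or $|j-j'|>1$, then the disjoint cycles $\gamma_{i,j,k}$ and $\gamma_{i',j',k'}$ lie in opposite closed half-spaces and are unlinked. The projections of $\gamma_{i,j,k}$ and $\gamma_{i+1,j+1,k}$ to a horizontal plane cross twice, at $(i+2,j+1)$ and $(i+1,j+2)$. The first cycle passes above at one crossing and below at the other, so their linking number is $\pm1$. Matching $\gamma_{i,j,k}$ with $\gamma_{i+1,j+1,k}$, we get a matrix which is triangular in the lexicographic order and nondegenerate, of size $m^3/4-O(m^2)$.

The total rank is at least $8\cdot\frac{m^3}8+4\cdot\frac{m^3}4-O(m^2)$. The claim on connectedness follows from the description of the subgraphs. $\square$

**Lemma 5.** *For every large even $m$ there is a polynomial of size $m+O(1)$ having a sheet of genus $2m^3+O(m^2)$.*

*Proof.* Start with $F$ and $\Gamma_\pm$ from Lemma 4. Move the lines which connect $\Gamma_+$ slightly, so that they miss $\Gamma_-$, and join them back to $\Gamma_+$ by short segments inside $\{F>0\}$. Let $h$ be the product of the squared distances to these lines. For small $\tau>0$, the polynomial $Fh+\tau$ is negative on $\Gamma_-$ and positive on a compact connected graph containing $\Gamma_+$.

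Repeat this with the signs interchanged. We obtain a polynomial $G$ of size $m+O(1)$ which has opposite signs on two *connected* graphs of linking rank at least $2m^3-O(m^2)$.

Let $n=m+O(1)$ be an even number greater than the size of $G$. For small $\tau>0$, the polynomial
$$G+\tau(1+x^n)(1+y^n)(1+z^n)$$
has the same signs on the graphs. It defines a surface in $(P^1)^3$ with no real points at infinity. A further small perturbation gives a nonsingular surface $Y$ of tridegree $(n,n,n)$ with $Y_{\mathbf R}\subset\mathbf R^3$.

Each component of $Y_{\mathbf R}$ separates $\mathbf R^3$, so the adjacency graph of the regions of $\mathbf R^3\setminus Y_{\mathbf R}$ is a tree. Our two graphs lie in different regions. Hence they lie on opposite sides of some component $S$. By Alexander duality, each side of $S$ has first Betti number equal to the genus $g$ of $S$. The linking pairing factors through the homology of the two sides, so $g\ge2m^3-O(m^2)$.

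On the other hand, $\chi(Y)=6n^3+O(n^2)$ and $h^{2,0}(Y)=(n-1)^3$, so $h^{1,1}(Y)=4n^3+O(n^2)$. Lemma 2 then gives $g\le 2m^3+O(m^2)$. $\square$

### 1.3. Sheets of prescribed genera

The genus in Lemma 5 is known only approximately. We correct it by a connected sum with a much smaller surface, for which a sharp constant is not needed.

**Lemma 6.** *For every $g\ge36$ there is a polynomial of degree $O(g^{1/3})$ whose whole real zero set is one sheet of genus $g$.*

*Proof.* Let $T$ be the Chebyshev polynomial of degree $2n$. It has $n$ minima with value $-1$ and $n-1$ maxima with value $1$. The function $2T(x)+2T(y)+3T(z)$ is a proper Morse function with negative critical values $-7$, $-3$ and $-1$. The critical points of value $-7$ are minima, and we view them as the vertices of an $n\times n\times n$ cubic grid. Those of values $-3$ and $-1$ have index 1. They correspond to the horizontal and to the vertical edges of this grid, respectively.

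Add a small linear function which separates the critical values near $-1$ and orders them lexicographically in $(x,y,z)$. The sublevel set of $-2$ consists of $n$ handlebodies of genus $(n-1)^2$. The next $n-1$ critical points lie over one vertical line of the grid and join these handlebodies into one. Each of the remaining $(n^2-1)(n-1)$ critical points with value near $-1$ adds one handle.

So the regular level sets include connected surfaces of all genera from $n(n-1)^2$ to $(2n+1)(n-1)^2$. For $n\ge4$ consecutive intervals of this form overlap. $\square$

**Lemma 7.** *For every $g\ge2$ there is a polynomial of size at most $(g/2)^{1/3}+O(g^{2/9})$ having a sheet of genus exactly $g$ in the open positive octant.*

*Proof.* Translations preserve the size, so the position of the sheet does not matter. Any finite number of values of $g$ is covered by polynomial approximation of smooth functions. Let $g$ be large.

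By Lemma 5 there is a polynomial $f$ of size $(g/2)^{1/3}+O(1)$ with a sheet $S$ of genus $g-g'$, where $36\le g'=O(g^{2/3})$. By Lemma 6 there is a polynomial $h$ of degree $O(g^{2/9})$ whose zero set is a sheet $S'$ of genus $g'$.

A generic linear function attains its maximum on $S'$ at a single nondegenerate point. So some plane meets $S'$ transversally along one circle, which bounds a disc in $S'$. Move this plane, together with $S'$, so that it becomes tangent to $S$ at a point. Then contract $S'$ towards that point by a homothety. The total degree of $h$ does not change. Once the contraction is strong enough, $S'$ meets $\{f=0\}$ transversally along one circle, which bounds discs $D\subset S$ and $D'\subset S'$.

Near this circle, $f$ and $h$ are transversal coordinates, and $S\setminus D$ and $S'\setminus D'$ bound one of the four quadrants. Let $\tau$ be small and have the sign of $fh$ in that quadrant. Then $fh-\tau$ has a sheet homeomorphic to $S\,\#\,S'$, and its size is as required. $\square$

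To put several sheets on one surface we need only the simplest case of Viro's gluing [16].

**Lemma 8.** *Let the exponents of $f$ and $g$ lie in sets $A$ and $B$ which are strictly separated by a plane parallel to a coordinate plane. Choose finitely many sheets of $f$ and of $g$ in the open positive octant. Then some polynomial with exponents in $A\cup B$ has disjoint copies of all of them among its sheets in this octant.*

*Proof.* Suppose, for instance, that the exponent of $x$ is less than $c$ on $A$ and greater than $c$ on $B$. Put
$$F_t(x,y,z)=f(x,y,z)+t^{-c}g(tx,y,z).$$
As $t\to+0$, we have $F_t\to f$ and $t^cF_t(x/t,y,z)\to g$. So $F_t$ has both families of sheets. They are disjoint, since $x$ stays bounded on the first family and tends to infinity on the second. $\square$

*Proof of Proposition 3.* Put $g_i=\lambda_i+1$ and let $f_i$ be the polynomial given by Lemma 7 for $g_i$. Its exponents lie in a cube with $a_i$ lattice points along each side, where
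$$a_i=O(d^{2/3}),\qquad a_i^3\le \tfrac12g_i+O(g_i^{8/9}).$$
Since $l\le d^2$, Hölder's inequality gives
$$\sum a_i^3\le\tfrac12|\lambda|+O\big(l^{1/9}d^{8/3}\big)=\tfrac12|\lambda|+O(d^{26/9}).$$

Put $b=[d^{3/4}]$ and divide $\mathbf Z^3$ into cubic cells with $b^3$ points each. The cells contained in $dK$ have $\operatorname{vol}(K)d^3-O(d^{11/4})$ points in total.

We pack translates of our cubes into these cells, giving each cell a regular array of cubes of a single side $a$. A full cell holds $[b/a]^3$ cubes and wastes a fraction $O(d^{-1/12})$ of its points. For each of the $O(d^{2/3})$ values of $a$, at most one cell is left partly filled. Hence the cells needed contain at most
$$\big(1+O(d^{-1/12})\big)\sum a_i^3+O(d^{2/3}b^3)\le\tfrac12|\lambda|+O(d^{35/12})$$
points. If $C$ is large, $dK$ contains enough cells.

Multiply each $f_i$ by a monomial to move its exponents into the assigned cube. This does not change its sheets in the open positive octant. Any collection of two or more of the packed cubes can be split into two non-empty parts by a plane parallel to a coordinate plane: use a wall between cells, or, if all the cubes lie in one cell, a wall of its array. Repeated application of Lemma 8 gives the required polynomial. $\square$

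### 1.4. The form of a typical surface

Since the two bounds in Theorem 1 agree, we can describe a typical element among the $H_d$ types. The answer is Vershik's limit shape for partitions [17].

**Proposition 9.** *Choose $M$ uniformly among the $H_d$ homeomorphism types, and fix $x>0$. Let $n_x$ be the number of parts of $\lambda(M)$ exceeding $xd^{3/2}$. Then, in probability as $d\to\infty$,*
$$\frac{|\lambda(M)|}{d^3}\to\frac13,\qquad \frac{n_x}{d^{3/2}}\to-\frac{\sqrt2}{\pi}\log\left(1-e^{-\pi x/\sqrt2}\right).$$

*Proof.* Each partition corresponds to at most $d^{O(1)}$ types. The first limit therefore follows from (1), (2) and Theorem 1.

For the second, put $\beta=\pi/\sqrt2$ and $q=\exp(-\beta d^{-3/2})$. Give each partition $\lambda$ the probability $q^{|\lambda|}\prod_{j\ge1}(1-q^j)$. The logarithm of the product is asymptotic to $-\frac{\pi^2}{6\beta}d^{3/2}$. So every partition satisfying (2) has probability at least
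$$\exp\left(-\Big(\frac\beta3+\frac{\pi^2}{6\beta}+o(1)\Big)d^{3/2}\right)=H_d^{-1+o(1)}.$$

Under this measure the multiplicities of the parts $j$ are independent geometric variables with ratios $q^j$. The mean of $n_x/d^{3/2}$ tends to $\int_x^\infty(e^{\beta t}-1)^{-1}dt$, which is the stated limit. The relevant ratios are at most $e^{-\beta x}<1$. By Chernoff's bound, any fixed deviation from the limit has probability at most $\exp(-cd^{3/2})$ for some $c>0$. Hence only $H_d^{1+o(1)}\exp(-cd^{3/2})=o(H_d)$ types show such a deviation. $\square$

## 2. Generalizations

Let $X$ be a connected nonsingular real projective threefold and $L$ a real ample divisor on it. Denote by $H(dL)$ the number of homeomorphism types of $Y_{\mathbf R}$ for nonsingular real surfaces $Y\in|dL|$.

### 2.1. Surfaces in a threefold

The polynomials of Proposition 3 can be carried over to $X$ with no loss of volume. We use the Okounkov body, much as Ito [9] does in his estimates of Seshadri constants.

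Fix a point $o\in X_{\mathbf R}$, real local parameters $x,y,z$ at $o$, and a real local trivialization of $L$. For a nonzero real section of $dL$, take the lexicographically least exponent in its Taylor series. Let $A_d\subset\mathbf Z^3_{\ge0}$ be the set of exponents so obtained. Complex sections give the same set, since both sets have $h^0(dL)$ elements. We need the following fact ([12; Lemma 2.2 and Theorem 2.3] and [10; Theorem 1.6]):

(∗∗) *There is a convex body $\Delta\subset\mathbf R^3_{\ge0}$ of volume $L^3/6$ such that, for every compact set $K$ in its interior, $dK\cap\mathbf Z^3\subset A_d$ for all large $d$.*

**Theorem 10.** *If $X_{\mathbf R}$ is non-empty and orientable, then*
$$\log H(dL)\sim\frac\pi3\sqrt{2L^3}\;d^{3/2}.$$

*Proof. Upper bound.* By adjunction, both Chern numbers of $Y\in|dL|$ equal $L^3d^3+O(d^2)$. By the Lefschetz theorem, $Y$ is connected and $H_1(Y)=H_1(X)$. So the total mod 2 Betti number of $Y$ is $O(d^3)$, and Noether's formula gives $h^{1,1}(Y)=\frac23L^3d^3+O(d^2)$.

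A non-orientable component of $Y_{\mathbf R}$ is one-sided in $X_{\mathbf R}$. Some loop therefore meets it once and misses all the other components. Thus the non-orientable components are independent in $H_2(X_{\mathbf R};\mathbf Z/2)$, and their number is bounded.

Lemma 2 now gives
$$|\lambda(Y_{\mathbf R})|\le\tfrac13L^3d^3+O(d^2),\tag{3}$$
and each partition corresponds to at most $d^{O(1)}$ types. It remains to apply (1).

*Lower bound.* Fix a small $\epsilon>0$ and a convex polytope $K$ in the interior of $\Delta$ with $\operatorname{vol}K>(1-\epsilon)L^3/6$. Let $d$ be large, and let $f=\sum c_qx^{q_1}y^{q_2}z^{q_3}$ have exponents in $dK$. By (∗∗), each of these monomials is the lexicographically least term of a real section $s_q$ of $dL$.

Choose an integer $w$ exceeding all coordinates of all points of $A_d$, and put $\|q\|=w^2q_1+wq_2+q_3$. Every other exponent $q'$ occurring in $s_q$ then satisfies $\|q'\|>\|q\|$. Hence the sections $\sigma_t=\sum c_q\,t^{-\|q\|}s_q$ satisfy
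$$\sigma_t(t^{w^2}x,\ t^wy,\ tz)\to f(x,y,z)\qquad(t\to+0),$$
uniformly on compact subsets of $\mathbf C^3$. So, for small $t$, the real zero set of $\sigma_t$ has a component for each sheet of $f$, homeomorphic to that sheet. By Bertini's theorem, a small real perturbation makes the surface nonsingular.

Put $N=[(1-\epsilon)L^3d^3/3]$. By Proposition 3, and as in the proof of Theorem 1, at least $\frac12p(N)$ partitions of $N$ are contained in some $\lambda(Y_{\mathbf R})$. By (3), one type contains at most $p([\epsilon L^3d^3])$ of them. Therefore
$$\liminf_{d\to\infty}\frac{\log H(dL)}{d^{3/2}}\ \ge\ \frac\pi3\sqrt{2L^3}\,\big(\sqrt{1-\epsilon}-\sqrt{3\epsilon}\big).$$
Now let $\epsilon\to0$. $\square$

### 2.2. Remaining questions

**1.** Orientability of $X_{\mathbf R}$ is used only in the upper bound. Without it, the number of non-orientable sheets need not be bounded, and the coefficient may be larger.

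**2.** Proposition 3 prescribes some of the sheets, not the whole real part. When $|\lambda|$ is close to its bound, Lemma 2 shows that the remaining sheets contribute only $o(d^3)$ to $|\lambda(Y_{\mathbf R})|$. The number of spheres is not controlled. It takes only polynomially many values, which is why the count is insensitive to the problem of its maximum.

**3.** The position of the sheets is ignored here. Isotopy classes of surfaces are far more numerous, the logarithm of their number being at least of order $d^3$ [14]. The corresponding coefficient is not known even for plane curves, where the upper bound comes from counting trees [13], [11].
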